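\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\tp}{top}

\begin{document}
\title{When Constant Congestion is Enough:\\ Weighted Disjoint Paths in Planar Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a supply graph with $k$ weighted demand pairs. A \emph{fractional routing} sends at most one unit of flow between each pair while respecting the capacities of $G$. An integral routing has \emph{congestion} $C$ if it exceeds the capacities by a factor of at most $C$. For planar $G$, with edge capacities and unit weights, it has been known since 2006 that a constant fraction of the value of any fractional routing can be attained integrally with constant congestion. For general weights, the known bound loses a factor $O(\log k)$.

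We remove this factor. For every $\eps\in(0,1/2]$ and arbitrary weights, a randomized polynomial-time algorithm rounds a fractional routing in a planar graph to an integral routing that has congestion $O(\log(1/\eps))$ and keeps a $1-\eps$ fraction of the weight in expectation. The same holds when the vertices have unit capacities, where to our knowledge no constant factor was known even for unit weights. It also holds for unsplittable flow under the no-bottleneck assumption.

To prove these results, we use notions of compliant demands and cut-sufficient minors in planar graphs. Wherever a random routing is overloaded, discarding a few non-compliant demands leaves a minor in which the cut condition suffices. The routings obtained in these minors are then merged by a parity argument.
\end{abstract}

\section{Introduction}\label{sec:intro}

How much of a fractional multiflow survives when every demand has to follow a single path? If all demands share a sink and the capacities are integers, nothing is lost. With many sources and sinks, almost everything may be lost, even in the plane. Garg, Vazirani and Yannakakis~\cite{GVY} gave a grid-like graph on $n$ vertices in which $\Omega(\sqrt n)$ demands can each send half a unit of flow, although no two of them have edge-disjoint paths.

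That example disappears when each edge may carry two paths. It is therefore natural to allow the capacities to be exceeded by a constant factor. Chekuri, Khanna and Shepherd~\cite{CKS09} proved that in planar graphs the loss then becomes constant, provided that the capacities are on the edges and the objective is the \emph{number} of demands routed. Their method gives up the flow crossing a sparse cut and charges it to the demands inside the cut. This charge cannot be paid when the demands given up are much more valuable than those inside.

Our main theorem says that the loss is constant for arbitrary weights, and in fact that it can be made arbitrarily small. For instance, $99\%$ of the weight of any fractional routing in a planar graph can be routed integrally with congestion bounded by an absolute constant. One proof covers both edge capacities and unit vertex capacities.

\subsection{Basic Definitions and Background}

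An instance consists of an undirected graph $G$ with positive integer capacities $c_e$, and \emph{demands} $i=1,\dots,k$. Demand $i$ has distinct ends $s_i,t_i$ and a weight $w_i\ge0$. A \emph{fractional routing} assigns an amount $f^i_P\ge0$ to each demand $i$ and each path $P$ between its ends, so that
\[
x_i:=\sum_P f^i_P\le 1\quad\text{for each demand } i,
\qquad
\sum_i\sum_{P\ni e}f^i_P\le c_e\quad\text{for each edge } e.
\]
Its \emph{value} is $w\cdot x=\sum_i w_ix_i$. A fractional routing of maximum value can be found by linear programming.

A \emph{routing} of a set $K$ of demands chooses one path between the ends of each $i\in K$. Its weight is $w(K)=\sum_{i\in K}w_i$. It has \emph{congestion} $C$ if each edge $e$ lies on at most $Cc_e$ of the paths. In the \emph{vertex version}, the edges are unconstrained and every vertex has capacity one; a path uses all of its vertices, including its ends. Finding a heaviest routing of congestion one is the maximum-weight edge-disjoint, or vertex-disjoint, paths problem.

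A set of demands satisfies the \emph{cut condition} if no cut separates more demands than it has capacity. A supply graph and a set of demand pairs are \emph{cut-sufficient} if this condition guarantees a feasible flow, whatever the capacities and the multiplicities of the pairs. The basic example is a set of demands with a common sink, where the flow can also be taken integral.

\subsection{Our Contributions}

Throughout, $0<\eps\le1/2$, and the constants in $O(\cdot)$ are absolute.

\begin{theorem}[Edge Routing Theorem]\label{thm:edge}
There is a randomized polynomial-time algorithm that, given a fractional routing in a planar graph, finds a routing of congestion $O(\log(1/\eps))$ and expected weight at least $(1-\eps)\,w\cdot x$.
\end{theorem}

\begin{theorem}[Vertex Routing Theorem]\label{thm:vertex}
The same holds for the vertex version.
\end{theorem}

With $\eps=1/2$, both maximum-weight disjoint paths problems have a $2$-approximation with constant congestion in planar graphs, relative to the flow relaxation. Since the weights are arbitrary, we also get a guarantee for each individual demand.

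\begin{corollary}\label{cor:marg}
In both versions, for every fractional routing in a planar graph, there is a probability distribution over routings of congestion $O(\log(1/\eps))$ in which every demand $i$ is routed with probability at least $(1-\eps)x_i$.
\end{corollary}

In the \emph{unsplittable flow} problem, demand $i$ has a size $d_i>0$, and its flow or path uses $d_i$ times as much capacity. The \emph{no-bottleneck assumption} is $\max_i d_i\le\min_e c_e$.

\begin{corollary}\label{cor:ufp}
Theorem~\ref{thm:edge} holds for unsplittable flow under the no-bottleneck assumption.
\end{corollary}

Our proof has parallels with the work of Chakrabarti, Fleischer and Weibel~\cite{CFW} on cut-sufficiency in series-parallel graphs. They examine an obstruction by contracting the instance to a minor in which cut-sufficiency is understood. They distinguish the tight cuts that separate a demand from those that its paths merely pass through. They also use the \emph{compliant} demands of Chekuri, Shepherd and Weibel~\cite{CSW}, for which the cut condition suffices, and show that a non-compliant demand has a unique position in a nested family of $2$-vertex-cuts.

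We use some of this terminology to describe how we repair a random routing. Sample a path for each demand from the fractional routing. A long path is likely to meet some overloaded place, so we cannot discard all the paths that do. Instead, we surround each such place by a cluster of faces and contract the rest of the graph. The demands that are compliant with the cluster form a single-sink instance in this minor. For them, only the cuts that separate their ends matter. However long its path is, a demand is non-compliant with only a constant number of clusters of each size (Lemma~\ref{lem:laminar}). We can therefore afford to discard the non-compliant demands at all overloaded places at once.

Section~\ref{sec:sample} selects the demands, and Section~\ref{sec:route} routes them. The results above are derived in Section~\ref{sec:apply}. Our bound on the congestion is a large constant; we do not reach the congestion $2$ that is known for unit weights and edge capacities.

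\subsection{Other Related Work}

Randomized rounding~\cite{RT} keeps the whole value in any graph, with congestion $O(\log n/\log\log n)$. With constant congestion, polylogarithmic approximations in general graphs are due to Chuzhoy~\cite{Chuzhoy} and Chuzhoy and Li~\cite{CL} for edges, and to Chekuri and Ene~\cite{CE} for vertices.

For planar graphs, Chekuri, Khanna and Shepherd~\cite{CKS04,CKS05} obtained a logarithmic approximation with edge congestion $2$, and a polylogarithmic one with constant vertex congestion. For unit weights, they later obtained a constant approximation with edge congestion $4$~\cite{CKS09}. S\'eguin-Charbonneau and Shepherd~\cite{SS} lowered this congestion to $2$. Chekuri, Naves and Shepherd~\cite{CNS} extended the unit-weight result to bounded genus and to $k$-sums. Grouping the demands by weight turns these results into $O(\log k)$-approximations for general weights. We know of no better bound for planar graphs with constant congestion.

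Constant factors for general weights were known in smaller classes, where they hold with congestion one. These include trees~\cite{CMS,Harb} and, by a theorem of Naves, Shepherd and Xia~\cite{NSX}, outerplanar graphs. Chekuri, Naves, Poremba and Shepherd~\cite{CNPS} study the rounding of planar multiflows whose paths do not cross. We make no assumption on the paths.

Several of our tools come from elsewhere. We use the sparse covers of Filtser~\cite{Filtser}, whose planar case is implicit in~\cite{BLT}, and the important separators of Marx~\cite{Marx,CLL}. Lemma~\ref{lem:double} is an instance of the double sampling argument of Vapnik and Chervonenkis, as used for $\eps$-nets in~\cite{HW}. Shifting paths by labelling faces goes back at least to Schrijver~\cite{Schrijver}. The merging step follows the pattern of Whitney-type Lipschitz extension~\cite{LN,LS}.

\section{Definitions and Preliminaries}\label{sec:prelim}

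We work in a model that contains both versions of the problem. Graphs may have loops and parallel edges.

\begin{definition}
A \emph{ring network} is a connected plane graph $G=(V,E)$ with a set of faces, called \emph{rings}, such that exactly one of the two sides of each edge is a ring.
\end{definition}

We identify a ring with its boundary, which is a connected subgraph. The rings partition $E$. A path \emph{uses} a ring if it contains one of its edges. In a fractional routing, the paths using any one ring carry at most one unit in total. The congestion of a routing is the largest number of its paths that use one ring. Sections~\ref{sec:sample} and~\ref{sec:route} prove the following.

\begin{theorem}[Rounding Theorem]\label{thm:ring}
For every fractional routing in a ring network, there is a random set $K$ of demands with $\E\,w(K)\ge(1-\eps)\,w\cdot x$ that always has a routing of congestion $O(\log(1/\eps))$.
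\end{theorem}

Fix a vertex $\omega\in V$. For a set $Z$ of rings, $G-Z$ is obtained by deleting their edges. The set $Z$ \emph{separates} a vertex from a set of vertices if no path of $G-Z$ joins them.

Let $X$ be the planar dual of $G$. We call its vertices \emph{nodes}, identify its edges with $E$, and write $d$ for distance in $X$, with unit edge lengths. The graph $X$ is connected and bipartite, with the rings on one side. We use three standard facts.
\begin{itemize}
\item The cuts of $G$ are the edge sets with all degrees even in $X$, and the same holds with $G$ and $X$ exchanged.
\item The \emph{central} cuts of $G$, those with both sides connected, are the cycles of $X$.
\item The complement of a spanning tree $T$ of $X$ is a spanning tree $T'$ of $G$. The fundamental cycle of an edge $e\notin T$ in $T$ is its fundamental cut in $T'$.
\end{itemize}

\subsection{Parity Identities}\label{sec:parity}

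We write $+$ and $\sum$ for the symmetric difference of sets. Given a routing $(P_i)_{i\in K}$, let $z(e)=\{i\in K:e\in P_i\}$, and let $z(Q)=\sum_{e\in Q}z(e)$ for $Q\subseteq E$. If $Q$ is a cut of $G$, then $z(Q)$ is the set of demands of $K$ that $Q$ separates.

A \emph{labelling} $h$ assigns a subset of $K$ to each node. For an edge $e=uv$ of $X$, an edge set $Q$ and a ring $b$, define
\[
z^h(e)=z(e)+h(u)+h(v),\qquad z^h(Q)=\sum_{e\in Q}z^h(e),\qquad z^h[b]=\bigcup_{e\in b}z^h(e).
\]
Adding the same set to all labels does not change $z^h$. If $Q$ is a path of $X$ from $u$ to $v$, then $z^h(Q)=z(Q)+h(u)+h(v)$.

\begin{lemma}\label{lem:shift}
\textup{(a)} For every routing $(P'_i)_{i\in K}$, there is a labelling $h$ with $z^h(e)=\{i:e\in P'_i\}$ for all $e$.

\textup{(b)} For every labelling $h$, there is a routing of $K$ in which demand $i$ uses ring $b$ only if $i\in z^h[b]$.
\end{lemma}
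\begin{proof}
(a) The set $P_i+P'_i$ has all degrees even in $G$, so it is the cut of $X$ defined by some set $U_i$ of nodes. Take $h(u)=\{i:u\in U_i\}$.

(b) The set $\{e:i\in z^h(e)\}$ differs from $P_i$ by a cut of $X$. So it has odd degree in $G$ exactly at $s_i$ and $t_i$, and contains a path between them.
\end{proof}

For a set $W$ of demands and $m\in\{0,1,\dots,\infty\}$, let $\pre(W,m)$ consist of the $\min(m,|W|)$ smallest elements of $W$.

\begin{lemma}\label{lem:prefix}
Suppose the sets $W_1,\dots,W_p$ agree outside a set $U$, and the numbers $m_1,\dots,m_p$ differ by at most $m$ or are all infinite. Then the sets $\pre(W_j,m_j)$ agree outside a superset of $U$ of size at most $2|U|+m$.
\end{lemma}
\begin{proof}
The infinite case is trivial. The $q$th element of the common part $W_j\setminus U$ has rank between $q$ and $q+|U|$ in each $W_j$. It lies in all the prefixes if $q\le\min_j m_j-|U|$, and in none if $q>\max_j m_j$. At most $|U|+m$ values of $q$ remain.
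\end{proof}

\subsection{Properties of Clusters}\label{sec:clusters}

A \emph{scale} is a number in $\{1,2,4,\dots\}$. The following is the planar case of Filtser's theorem on strong sparse partition covers.

\begin{theorem}[{\cite[Theorem 1]{Filtser}}]\label{thm:cover}
There are constants $N$ and $\lambda$ such that, for every planar graph $X$ and every $r\ge1$, one can find in expected polynomial time $N$ partitions of the nodes with two properties. Each part induces a connected subgraph of diameter at most $\lambda r$. Each ball of radius $2r$ is contained in a part of one of the partitions.
\end{theorem}

We take $\lambda\ge2$ to be a power of two, and fix such partitions for every scale $r$. Their parts are the \emph{clusters of scale $r$}. Parts of different partitions count as different clusters. In each cluster $B$, fix a root $o_B$ and a breadth-first search tree $T_B$ of $X[B]$. For $v\in B$, let $T_B[v]$ be the tree path from $v$ to $o_B$. It has at most $\lambda r$ edges and at most $\lambda r$ rings.

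A ring is \emph{interior} to $B$ if it lies in $B$ together with all its neighbours in $X$. The \emph{pieces} of $B$ are the components left when the rings interior to $B$ are deleted from $G$. Let $D(B)$ be the set of vertices outside the piece containing $\omega$.

\begin{definition}
A demand is \emph{non-compliant} with $B$ if its ends lie in two different pieces of $B$, neither of which contains $\omega$. Otherwise it is \emph{compliant} with $B$.
\end{definition}

If the pieces are contracted, each compliant demand either vanishes or has an end at $\omega$. So the compliant demands form a cut-sufficient instance in this minor.

\begin{lemma}\label{lem:laminar}
Let $B$ and $B'$ be different clusters of one partition. Then $D(B)$ and $D(B')$ are disjoint or nested, and no demand is non-compliant with both clusters.
\end{lemma}
\begin{proof}
The boundaries of the faces in $B'$ form a connected subgraph of $G$. This subgraph has no edge of a ring interior to $B$, because both sides of such an edge are in $B$. So a single piece $U$ of $B$ contains all the rings interior to $B'$. Likewise, a single piece $U'$ of $B'$ contains all the rings interior to $B$.

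Any other piece of $B'$ has no edge of a ring interior to $B$. Since $G$ is connected, it meets a ring interior to $B'$. It therefore lies in $U$, and so $U\cup U'=V$.

If $\omega\in U\cap U'$, then $D(B)=V\setminus U$ and $D(B')=V\setminus U'$ are disjoint. Otherwise, say $\omega\notin U$. Then $D(B')=V\setminus U'\subseteq U\subseteq D(B)$. In the first case no demand has its ends in both sets. In the second, a demand with both ends in $D(B')$ has them in one piece of $B$.
\end{proof}

The next lemma will handle the non-compliant demands of small clusters.

\begin{lemma}\label{lem:guard}
Let $B$ be a cluster of scale $r$. To each path $P$ of $G$ one can assign a path $P^B$ with the same ends, and a set $Z_B(P)$ of at most $12\lambda r$ rings, with the following property. Suppose the paths $P^B$, for $P$ in a nonempty collection $\mathcal P$, all use one ring interior to $B$. Then there is $P\in\mathcal P$ such that every path of $\mathcal P$ uses a ring of $Z_B(P)$.
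\end{lemma}
\begin{proof}
If $B$ is a single node, it has no interior ring. Otherwise, call the faces of $X[B]$ \emph{regions}. Every vertex of $G$ lies in a region, and vertices in the same region are connected in $G$ by edges outside $X[B]$.

Place an \emph{apex} in each region, and join it to every corner of the region. All faces of the resulting graph are triangles. Extend $T_B$ to a spanning tree of it in which the apexes are leaves. We use the standard tree decomposition associated with such a tree~\cite{Eppstein}: the non-tree edges link the triangles into a tree, and the bag of a triangle is the union of the tree paths from its three corners to $o_B$. Each bag contains exactly one apex and at most $3\lambda r$ rings. Root the decomposition. For a connected subgraph $L$, the bags meeting $L$ form a subtree; let $\tp(L)$ be its highest bag.

Whenever $P$ traverses an edge of $X[B]$, it moves between regions incident with the ring of that edge. So $P$ defines a walk that alternates between apexes and rings used by $P$. Let $\widehat P$ be a simple path inside this walk, with the same ends. A ring of $B$ has a vertex in each region incident with it. So $\widehat P$ lifts to a walk in $G$ between the ends of $P$ that uses no interior ring outside $\widehat P$. Let $P^B$ be a path inside this walk, with the same ends.

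Let $p$ be the apex in $\tp(\widehat P)$. The \emph{legs} of $P$ are the components of $\widehat P-p$; there are at most two. The apex in the top bag of a leg $L$ is again $p$. This is clear if $p\notin\widehat P$. Otherwise some bag contains both $p$ and a node of $L$, and $\tp(L)$ lies between that bag and $\tp(\widehat P)$. Thus no leg contains the apex of its own top bag. Let $Z_B(P)$ consist of the rings in $\tp(p)$ and in the top bags of the legs.

Now suppose that all $P^B$, for $P\in\mathcal P$, use the interior ring $b$. Each $P\in\mathcal P$ has a leg containing $b$, and the top bags of these legs are ancestors of $\tp(b)$. Choose $P$ whose leg $L$ has the lowest top bag, and let $p$ be the apex in that bag. Any leg $L'$ among those considered meets $\tp(L)$. If it meets it in a ring, that ring is in $Z_B(P)$. Otherwise $p\in L'$. Then $p\notin\tp(L')$, so $\tp(L')$ is a proper ancestor of $\tp(p)$. Hence $L'$ has a node common to $\tp(p)$ and its parent. This node is not $p$, so it is a ring of $Z_B(P)$. In both cases, the path to which $L'$ belongs uses a ring of $Z_B(P)$.
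\end{proof}

\subsection{Properties of Fences}

Fences play the role of central cuts when the capacities are on rings. A set $Z$ of rings is a \emph{fence around} a vertex $s$ if the component of $s$ in $G-Z$ avoids $\omega$ and meets every ring of $Z$.

\begin{lemma}\label{lem:split}
For every set $Z$ of rings, there are sets $Z_1,\dots,Z_m\subseteq Z$ with $\sum_j|Z_j|\le13|Z|$ such that:

\textup{(a)} every vertex that $Z$ separates from $\omega$ has some $Z_j$ as a fence;

\textup{(b)} any two rings of $Z_j$ are at distance at most $|Z_j|$ in $X$.
\end{lemma}
\begin{proof}
Let $C_0$ be the component of $\omega$ in $G-Z$. Remove from $Z$ the rings that do not meet $C_0$; this does not change $C_0$. For each other component $C$ of $G-Z$, let $Z_C$ be the set of rings of $Z$ meeting $C$. It is a fence around every vertex of $C$. Let $Z_1,\dots,Z_m$ be the distinct sets $Z_C$. This gives (a).

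Among the edges of the rings of $Z_C$, take a minimal set separating $C$ from $C_0$. It is a central cut, and so a cycle of $X$. Every ring of $Z_C$ meets both $C$ and $C_0$, and so has an edge in this cut. The rings on the cycle are therefore exactly those of $Z_C$, and its length is $2|Z_C|$. This gives (b).

For the total size, keep one component $C$ for each $Z_j$. The simple bipartite graph of incidences between these components and the rings of $Z$ is planar. At most $|Z|$ of the components have degree one. At most $3|Z|$ have degree two, since they define a simple planar graph on $Z$. If the others have total degree $e$, Euler's formula gives $e\le2(|Z|+e/3)$, so $e\le6|Z|$. The total is at most $13|Z|$.
\end{proof}

We use the following form of the bound on important separators~\cite{Marx,CLL}; see also~\cite[Chapter~8]{Cygan}. Let $s$ and $y$ be non-adjacent vertices of a graph. For an $s$--$y$ vertex separator $Z$, let $R(Z)$ be the set reachable from $s$ after $Z$ is deleted. For each $q$, there is a list of at most $4^q$ separators of size at most $q$ such that every separator $Z$ of size at most $q$ has $R(Z)\subseteq R(Z')$ for some listed $Z'$. The list can be computed in time $4^q$ times a polynomial.

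\begin{lemma}\label{lem:important}
Let $Y\subseteq V$ with $\omega\in Y$, let $s\notin Y$, and let $q\ge1$. There is a family $\mathcal Z(s,Y,q)$ of at most $4^q$ sets, each of at most $q$ rings, with the following property. Let $Z$ be a fence around $s$ of size at most $q$ that separates $s$ from $Y$. Then some $Z'\in\mathcal Z(s,Y,q)$ separates from $Y$ every vertex that $Z$ separates from $Y$.
\end{lemma}
\begin{proof}
Form a graph on the rings together with $s$ and a new vertex $y$. Join two rings if they share a vertex, join $s$ to the rings containing it, and join $y$ to the rings meeting $Y$. A set of rings separates $s$ from $Y$ exactly when it is an $s$--$y$ separator here. Let $\mathcal Z(s,Y,q)$ be the list above, and choose $Z'$ in it with $R(Z)\subseteq R(Z')$.

Since $Z$ is a fence, each of its rings is adjacent to $R(Z)$, and so lies in $R(Z')\cup Z'$. Consider a path to $Y$ from a vertex that $Z$ separates from $Y$. It uses a ring of $Z$. If it used no ring of $Z'$, we would have $y\in R(Z')$, which is false.
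\end{proof}

\section{Selecting the Demands via Sampling}\label{sec:sample}

Number the demands so that $w_1\ge\dots\ge w_k$. Let $\theta\ge144\lambda^2$ be an integer, and let $r_0=2\lambda$. Independently for each demand $i$, choose $P_i=P$ with probability $f^i_P$, and choose no path with probability $1-x_i$. Let $R$ be the set of \emph{sampled} demands, those that receive a path.

For a set $Z$ of rings, let $\load(Z)$ be the number of sampled demands whose path uses a ring of $Z$. Its expectation is at most $|Z|$. A sum of independent $0/1$ variables with mean at most $t/6$ reaches $t$ with probability at most $2^{-t}$. Applying this to the demands other than $i$, we get, for every integer $t\ge6|Z|$,
\begin{equation}\label{eq:tail}
\Pr[\,\load(Z)>t\mid P_i=P\,]\le2^{-t}.
\end{equation}

\subsection{The Four Rules}

A node $v$ is \emph{light at scale $r$} if, for every cluster $B$ of scale $r$ containing $v$, the set of rings on $T_B[v]$ has load at most $\theta r$. This always holds when $r\ge k$. Let $\rho(v)$ be the least scale such that $v$ is light at all scales $r\ge\rho(v)$. A cluster $B$ of scale $r$ is \emph{hot} if $\rho(o_B)>r$.

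Let $A$ be a cluster of scale $r$, let $B\subseteq A$ be a cluster of scale at most $r$, and let $v\in B$. The edge set
\[
Q(B,A,v)=T_B[v]+T_A[v]+T_A[o_B]
\]
comes from a closed walk of $X$, so it is a cut of $G$. We call it a \emph{test cut of scale $r$}. It has at most $3\lambda r$ edges, so the demands it separates have total $x$-value at most $3\lambda r$.

We discard a sampled demand $i$ if any of the following rules applies. All four rules refer to the full sample.
\begin{description}
\item[Rule 1.] The demand is non-compliant with a hot cluster.
\item[Rule 2.] The demand is non-compliant with a cluster $B$ of scale $r_0$, and $\load(Z_B(P_i))>\theta$.
\item[Rule 3.] For some end $s$ of the demand, some scale $r$ and some partition of that scale, the following holds. Among the sets $D(B)$, with $B$ in the partition, there is one that contains $s$ but not the other end. If $D$ is the largest such set, then $\load(Z')>\theta q$ for some integer $q\ge r$ and some $Z'\in\mathcal Z(s,V\setminus D,q)$.
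\item[Rule 4.] For some scale $r$, a test cut of scale $r$ separates $i$ and separates more than $\theta r$ demands of $R\cap\{1,\dots,i\}$.
\end{description}
The largest set in Rule~3 is unique by Lemma~\ref{lem:laminar}. Let $K$ be the set of sampled demands that are not discarded. Rules~3 and~4 give $K$ two restricted forms of the cut condition.

\begin{lemma}\label{lem:cuts}
\textup{(a)} Let $Z$ be a set of rings interior to a cluster $B$ of scale $r$. At most $\theta\max(r,|Z|)$ demands of $K$ have $Z$ as a fence around one end and have the other end outside $D(B)$.

\textup{(b)} A test cut of scale $r$ separates at most $\theta r$ demands of $K$.
\end{lemma}
\begin{proof}
(a) Let $I$ be the set of these demands, assumed nonempty, and let $s_j$ be the fenced end of $j\in I$. The piece $V\setminus D(B)$ contains $\omega$ and is connected in $G-Z$. So $Z$ separates each $s_j$ from $V\setminus D(B)$; in particular $s_j\in D(B)$.

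Let $D_j$ be the set that Rule~3 associates with $s_j$ and the partition containing $B$. Every $D_j$ contains $D(B)$, so these sets are nested. Choose $i\in I$ with $D_i$ smallest, and put $Y=V\setminus D_i$ and $q=\max(r,|Z|)$. For every $j\in I$, we have $t_j\in Y$, and $Z$ separates $s_j$ from $Y$. By Lemma~\ref{lem:important}, a single $Z'\in\mathcal Z(s_i,Y,q)$ separates all the $s_j$ from $Y$. So every $P_j$ uses a ring of $Z'$. Since $i$ was not discarded, $|I|\le\load(Z')\le\theta q$.

(b) Rule~4 did not apply to the last demand of $K$ that the cut separates.
\end{proof}

\subsection{The Weight of the Discarded Demands}

\begin{lemma}\label{lem:loss123}
Given that demand $i$ is sampled, the probability that one of Rules~1--3 applies to it is $O(2^{-\theta})$.
\end{lemma}
\begin{proof}
Condition on $P_i$, and use~\eqref{eq:tail}. A cluster of scale $r$ is hot only if its root fails to be light at some scale $r'\ge r$. This has probability at most $\sum_{r'\ge r}N2^{-\theta r'}=O(2^{-\theta r})$. By Lemma~\ref{lem:laminar}, the demand is non-compliant with at most $N$ clusters of each scale, and these clusters do not depend on the sample. Summing over scales bounds Rule~1.

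Rule~2 concerns at most $N$ sets, each of at most $12\lambda r_0\le\theta/6$ rings. It applies with probability at most $N2^{-\theta}$.

In Rule~3, each $q$ occurs with at most $q$ scales. So this rule applies with probability at most $2N\sum_{q\ge1}q\,4^q2^{-\theta q}=O(2^{-\theta})$.
\end{proof}

A demand may be separated by arbitrarily many test cuts of one scale, so Rule~4 needs a different argument. We show that there are few essentially different test cuts per demand on average.

\begin{lemma}\label{lem:traces}
For every set $I$ of $m\ge1$ demands, the test cuts of scale $r$ separate $O(r^2m)$ distinct subsets of $I$.
\end{lemma}
\begin{proof}
There are $O(r)$ ways to choose the partition $\mathcal A$ containing $A$ and the partition $\mathcal B$ containing $B$. Fix them. Then $v$ determines $A$ and $B$. When $B\subseteq A$, let $\psi(v)$ be the subset of $I$ separated by $Q(B,A,v)$. We show that $\psi$ takes $O(rm)$ values.

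Extend the trees $T_A$, for $A\in\mathcal A$, to a spanning tree $T$ of $X$. Let $T'$ be the complementary spanning tree of $G$. For $e\in T'$, let $C(e)$ be its fundamental cycle in $T$, and let $\varphi(e)$ be the subset of $I$ separated by the cut $C(e)$. For $e\in T$, let $\varphi(e)=\emptyset$. A set with all degrees even in $X$ is the sum of the fundamental cycles of its edges outside $T$. Hence
\[
\psi(v)=\sum_{e\in T_B[v]}\varphi(e).
\]

Let $S$ be the smallest subtree of $T'$ containing the ends of all demands of $I$. Splitting $S$ at these ends and at its branch vertices gives fewer than $4m$ paths, which we call \emph{segments}. The function $\varphi$ is empty outside $S$, and takes a single value $\varphi(\Sigma)$ on each segment $\Sigma$.

Call an edge of $T'$ \emph{short} if its two end nodes lie in one cluster of $\mathcal A$. Its fundamental cycle then has at most $2\lambda r+1$ nodes. Every edge of $S$ on $T_B[v]$ is short. If a segment $\Sigma$ has short edges, let $e_1$ and $e_2$ be the first and last of them along $\Sigma$. Let $W(\Sigma)$ be the set of the $O(r)$ nodes on $C(e_1)$ or $C(e_2)$.

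We claim that every path of $X$ from an end of a short edge $e\in\Sigma$ to an end of an edge $e'\in S\setminus\Sigma$ meets $W(\Sigma)$. Say $e'$ lies beyond the end of $\Sigma$ on the side of $e_1$. If $e=e_1$, the claim is clear. Otherwise $e$ and $e'$ are in different components of $T'-e_1$. They then lie on opposite sides of the closed curve $C(e_1)$, and the path meets that curve.

Now follow $T_B[v]$ from $v$ to $o_B$. If it has no edge of $S$, then $\psi(v)=\emptyset$. Otherwise let $\Sigma$ be the segment of its first such edge. If it has no edge of another segment, then $\psi(v)$ is $\emptyset$ or $\varphi(\Sigma)$. If it has one, then by the claim it reaches a node $y\in W(\Sigma)$ before traversing any such edge. In that case $\psi(v)$ is $\psi(y)$ or $\psi(y)+\varphi(\Sigma)$. There are $O(rm)$ pairs $(\Sigma,y)$.
\end{proof}

\begin{lemma}\label{lem:double}
Let $\mathcal F$ be a family of subsets of a set $J$ of demands, each of total $x$-value at most $t/8$. Suppose that for every nonempty $I\subseteq J$ there are at most $M|I|$ distinct sets $F\cap I$ with $F\in\mathcal F$. Let $\xi$ be the number of sampled demands that belong to some $F\in\mathcal F$ with $|F\cap R|>t$. Then
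\[
\E\,\xi\le24Me^{-t/16}\sum_{i\in J}x_i .
\]
\end{lemma}
\begin{proof}
Restrict $R$ to $J$, let $R'$ be an independent copy of it, and put $I=R\cup R'$. Let $\xi'$ be the sum of $|U|$ over the distinct sets $U=F\cap I$ with $|U|>t$ and $|U\cap R'|\le|U|/4$.

First fix $R$. Choose one $F$ for each distinct set $F\cap R$ of size more than $t$. These sizes add up to at least $\xi$, and the corresponding sets $F\cap I$ are distinct. By Markov's inequality, each chosen $F$ has $|F\cap R'|\le t/4$ with probability at least $1/2$. So $\E\,\xi\le2\,\E\,\xi'$.

Now fix $I$ instead. Its elements belong to $R'$ independently, element $i$ with probability $1/(2-x_i)\ge1/2$. By Hoeffding's inequality, a subset of $I$ of size $u$ has at most $u/4$ elements in $R'$ with probability at most $e^{-u/8}$. For $u>t$ we have $ue^{-u/8}\le6e^{-t/16}$. So $\E[\xi'\mid I]\le6Me^{-t/16}|I|$. Finally, $\E|I|\le2\sum_{i\in J}x_i$.
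\end{proof}

\begin{lemma}\label{lem:loss}
We have $\E\,w(K)\ge\bigl(1-O(e^{-\theta/16})\bigr)\,w\cdot x$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:loss123}, only Rule~4 remains. Let $p_i$ be the probability that $i$ is sampled and Rule~4 applies to it. Fix $j$ and a scale $r$. Apply Lemma~\ref{lem:double} to $J=\{1,\dots,j\}$ and the subsets of $J$ separated by test cuts of scale $r$. We may take $t=\theta r\ge24\lambda r$ and, by Lemma~\ref{lem:traces}, $M=O(r^2)$. Every $i\le j$ to which Rule~4 applies at scale $r$ is counted by $\xi$. Summing over scales gives
\[
\sum_{i\le j}p_i\le\eta\sum_{i\le j}x_i,
\qquad\text{where}\quad
\eta=\sum_r O(r^2)\,e^{-\theta r/16}=O(e^{-\theta/16}).
\]
Multiply this by $w_j-w_{j+1}\ge0$, with $w_{k+1}=0$, and sum over $j$. We get $\sum_iw_ip_i\le\eta\,w\cdot x$.
\end{proof}

\section{Proof of the Rounding Theorem}\label{sec:route}

By Lemma~\ref{lem:loss}, some $\theta=O(\log(1/\eps))$ gives $\E\,w(K)\ge(1-\eps)\,w\cdot x$. It remains to show that, for every outcome of the sampling, $K$ has a routing of congestion $O(\theta)$. We first find routings with low congestion inside one cluster (Lemma~\ref{lem:local}). We then merge them (Lemma~\ref{lem:merge}).

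\subsection{Compliance creates a local routing}

Let $\kappa=14r_0\theta$.

\begin{lemma}\label{lem:local}
Let $B$ be a cluster of scale $r$. Suppose that $r=r_0$, or that every cluster of scale at most $r$ meeting $B$ is hot. Then $K$ has a routing in which each ring interior to $B$ is used at most $\kappa$ times.
\end{lemma}
\begin{proof}
A demand with both ends in one piece of $B$ is routed inside that piece, and uses no interior ring.

If $B$ is hot, Rule~1 leaves no demand of $K$ non-compliant with $B$. Otherwise $r=r_0$, and we route each non-compliant demand $i$ along $P_i^B$. By Lemma~\ref{lem:guard}, the number of these paths using a given interior ring is at most $\load(Z_B(P_i))$ for one of these demands $i$. By Rule~2, this is at most $\theta$.

Let $I$ be the set of remaining demands of $K$. Each has one end, say $s_i$, in $D(B)$, and the other end $t_i$ in the piece of $\omega$.

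\begin{claim}\label{clm:fence}
Let $Z$ be a set of $q\ge1$ rings interior to $B$, any two at distance at most $q$. Then $Z$ is a fence around $s_i$ for at most $r_0\theta q$ demands $i\in I$.
\end{claim}
\begin{proof}
If $r=r_0$ or $q\ge r$, this follows from Lemma~\ref{lem:cuts}(a). Otherwise let $r'$ be the least scale with $r'\ge q$, so that $r'\le r$ and $r'<2q$. Let $B'$ be a cluster of scale $r'$ containing the ball of radius $2r'\ge q+1$ around a ring of $Z$. All rings of $Z$ are interior to $B'$. The cluster $B'$ meets $B$, so it is hot.

Suppose $Z$ is a fence around $s_i$. Then $s_i\in D(B')$. The vertex $t_i$ is connected to $\omega$ in $G-Z$, so $s_i$ and $t_i$ lie in different pieces of $B'$. By Rule~1, demand $i$ is compliant with $B'$, and hence $t_i\notin D(B')$. Lemma~\ref{lem:cuts}(a), applied to $B'$, bounds the number of such demands by $\theta r'\le r_0\theta q$.
\end{proof}

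By Lemma~\ref{lem:split} and Claim~\ref{clm:fence}, any set $Z$ of interior rings separates $s_i$ from $\omega$ for at most $13r_0\theta|Z|$ demands $i\in I$. Replace each interior ring by a new vertex of capacity $13r_0\theta$, adjacent to the vertices of the ring, and leave everything else unconstrained. We have just verified the cut condition for sending one unit from each $s_i$ to the single sink $\omega$. By the max-flow min-cut theorem, there are paths from the $s_i$ to $\omega$ that use each interior ring at most $13r_0\theta$ times. Extend them to the $t_i$ inside the piece of $\omega$, and remove any cycles. In total, each interior ring is used at most $13r_0\theta+\theta\le\kappa$ times.
\end{proof}

\subsection{Merging the local routings}

\begin{lemma}\label{lem:merge}
The set $K$ has a routing of congestion $O(\theta)$.
\end{lemma}
\begin{proof}
Define $z$ from the sampled paths $(P_i)_{i\in K}$, as in Section~\ref{sec:parity}. By Lemma~\ref{lem:shift}(b), it is enough to find a labelling $h$ with $|z^h[b]|=O(\theta)$ for every ring $b$. For a cluster $B$ and $v\in B$, put $g_B(v)=z(T_B[v])$. By the definition of $\rho$ and by Lemma~\ref{lem:cuts}(b),
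\begin{align}
|g_B(v)|&\le\theta r&&\text{if $B$ has scale $r\ge\rho(v)$,}\label{eq:light}\\
|z(Q)|&\le\theta r&&\text{if $Q$ is a test cut of scale $r$.}\label{eq:test}
\end{align}

We begin by choosing a working scale at each node. Let
\[
\sigma(v)=\min_a\,\bigl(\rho(a)+d(a,v)\bigr),
\]
and let $a(v)$ be a node attaining the minimum. Then $\sigma(v)\le\rho(v)$ and $|\sigma(u)-\sigma(v)|\le d(u,v)$. Put $\Lambda=8\lambda^2$. Let $r(v)$ be the largest scale $r$ with $\Lambda r\le\sigma(v)$, or $1$ if there is none. Choose a cluster $B(v)$ of scale $r(v)$ containing the ball of radius $2r(v)$ around $v$. The clusters $B(v)$ are called \emph{active}.

\begin{claim}\label{clm:scale}
If $u$ lies in an active cluster of scale $r$, then $\sigma(u)<3\Lambda r$ and $r/2\le r(u)\le2r$.
\end{claim}
\begin{proof}
Let the cluster be $B(v)$. We have $\sigma(v)<2\Lambda r$ and $d(u,v)\le\lambda r\le\Lambda r/2$. This gives both upper bounds. The lower bound is trivial if $r=1$. Otherwise $\sigma(v)\ge\Lambda r$, so $\sigma(u)\ge\Lambda r/2$.
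\end{proof}

\begin{claim}\label{clm:active}
For every active cluster $B$, there is a labelling $h_B$ with $|z^{h_B}[b]|\le\kappa$ for all rings $b\in B$.
\end{claim}
\begin{proof}
Let $B=B(v)$ have scale $r$. Let $B^+$ be a cluster of scale $2\lambda r$ containing the ball of radius $4\lambda r$ around $v$. Every ring of $B$ is interior to $B^+$.

If $r=1$, then $B^+$ has scale $r_0$. Suppose $r>1$, and let $B'$ be a cluster of scale at most $2\lambda r$ meeting $B^+$. Its root is within distance $4\lambda^2r$ of $v$, so
\[
\rho(o_{B'})\ge\sigma(o_{B'})\ge\Lambda r-4\lambda^2r>2\lambda r .
\]
Thus $B'$ is hot. In both cases Lemma~\ref{lem:local} applies to $B^+$, and Lemma~\ref{lem:shift}(a) gives $h_B$.
\end{proof}

We are still free to add a fixed set to all labels of $h_B$. For an active cluster $B$ of scale $r$, let $B^*$ be a cluster of scale $4\Lambda r$ containing the ball of radius $8\Lambda r$ around $o_B$. It contains $B$ and, by Claim~\ref{clm:scale}, the node $a(u)$ for each $u\in B$. We normalize $h_B$ so that $h_B(o_B)=g_{B^*}(o_B)$. The next claim says that overlapping clusters now have nearly the same labels.

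\begin{claim}\label{clm:close}
There are an integer $L=O(\theta)$ and a labelling $h_0$ such that $|h_B(u)+h_0(u)|\le L\,r(u)$ whenever $B$ is active and $u\in B$.
\end{claim}
\begin{proof}
Fix $u$, and put $a=a(u)$ and $r'=8\lambda\Lambda\,r(u)$. Let $A$ be a cluster of scale $r'$ containing the ball of radius $2r'$ around $u$. Define $h_0(u)=g_A(u)$.

Let $B\ni u$ be active, of scale $r\le2r(u)$. The cluster $B^*$ contains $u$ and has scale at most $r'/\lambda$, so $B^*\subseteq A$. Expanding the definitions,
\begin{align*}
z^{h_B}(T_B[u])+z(Q(B,B^*,u))&=h_B(u)+g_{B^*}(u),\\
z(Q(B^*,A,u))+z(Q(B^*,A,a))+g_{B^*}(a)+g_A(a)&=g_{B^*}(u)+g_A(u).
\end{align*}
So $h_B(u)+h_0(u)$ is the sum of the six sets on the left. Every edge of $T_B[u]$ belongs to a ring of $B$, so the first set has size at most $\kappa\lambda r$. The three test cuts contribute at most $\theta r'$ each, by~\eqref{eq:test}. Finally $\rho(a)\le\sigma(u)<3\Lambda r$, which is below the scales of $B^*$ and $A$. So the last two sets have size at most $\theta r'$ each, by~\eqref{eq:light}. The total is $O(\theta)\,r(u)$.
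\end{proof}

Number the partitions of each scale from $1$ to $N$. Colour an active cluster of scale $r$ by the number of its partition together with $\log_2r$ modulo $3$. By Claim~\ref{clm:scale}, the scales of two active clusters with a common node differ by a factor of at most $4$. So different active clusters of one colour are disjoint. Number the colours from $1$ to $3N$.

Put $M=6NL$, and let
\[
\depth_B(u)=\max\bigl(d(u,V(X)\setminus B)-1,\ 0\bigr),
\]
which is infinite if $B=V(X)$. We define labellings $h_1,\dots,h_{3N}$ in turn. If $u$ lies in no active cluster of colour $j$, let $h_j(u)=h_{j-1}(u)$. If it lies in such a cluster $B$, let
\begin{equation}\label{eq:step}
h_j(u)=h_{j-1}(u)+\pre\bigl(h_{j-1}(u)+h_B(u),\ M\depth_B(u)\bigr).
\end{equation}
In words, the label of $u$ moves towards $h_B(u)$ by an amount proportional to the depth of $u$ in $B$.

Fix a ring $b$. Let $\Gamma$ consist of $b$ and its neighbours in $X$, and let $\ell_j=|z^{h_j}[b]|$.

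\begin{claim}\label{clm:reset}
If $B(b)$ has colour $j$, then $\ell_j\le\kappa$.
\end{claim}
\begin{proof}
Let $B=B(b)$ have scale $r$, and let $u\in\Gamma$. Then $u\in B$ and $\depth_B(u)\ge2r-1\ge r$. Let $U$ be the union of the sets $h_{B'}(u)+h_0(u)$ over the at most $3N$ active clusters $B'\ni u$. By induction, all of $h_0(u),h_1(u),\dots$ agree outside $U$, and $h_B(u)$ agrees with them there. By Claims~\ref{clm:scale} and~\ref{clm:close},
\[
|h_{j-1}(u)+h_B(u)|\le|U|\le3NL\,r(u)\le Mr .
\]
So~\eqref{eq:step} gives $h_j(u)=h_B(u)$ for all $u\in\Gamma$, and Claim~\ref{clm:active} applies.
\end{proof}

\begin{claim}\label{clm:grow}
For every $j$, we have $\ell_j\le2\ell_{j-1}+2\kappa+2M$.
\end{claim}
\begin{proof}
A node of $\Gamma$ can have positive depth only in a cluster containing $b$. So if no active cluster of colour $j$ contains $b$, then no label on $\Gamma$ changes. If an active cluster $B$ of colour $j$ contains $b$, then~\eqref{eq:step} holds with this $B$ for all $u\in\Gamma$, including those outside $B$.

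In the latter case, let $W_u=h_{j-1}(u)+h_B(u)$ and $U=z^{h_{j-1}}[b]\cup z^{h_B}[b]$. For each edge $e=bu$,
\[
W_b+W_u=z^{h_{j-1}}(e)+z^{h_B}(e)\subseteq U.
\]
So the sets $W_u$, for $u\in\Gamma$, agree outside $U$. The numbers $M\depth_B(u)$ differ by at most $2M$, or are all infinite. By Lemma~\ref{lem:prefix}, the prefixes added in~\eqref{eq:step} agree outside a set $U'\supseteq U$ of size at most $2|U|+2M$. Hence $z^{h_j}[b]\subseteq U'$. Since $|U|\le\ell_{j-1}+\kappa$, the claim follows.
\end{proof}

By Claims~\ref{clm:reset} and~\ref{clm:grow}, we have $\ell_{3N}\le2^{3N}(3\kappa+2M)=O(\theta)$. This holds for every ring, so $h=h_{3N}$ is the labelling we need. This proves Lemma~\ref{lem:merge}, and with it Theorem~\ref{thm:ring}.
\end{proof}

\section{Disjoint Paths and Unsplittable Flows in Planar Instances}\label{sec:apply}

We now derive the results of Section~\ref{sec:intro}, leaving the running time to Section~\ref{sec:alg}. Connected components can be treated separately.

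\begin{proof}[Proof of Theorem~\ref{thm:edge}]
We may assume $c_e\le k$. Replace each edge $e$ by $c_e$ parallel edges, and share its flow equally among them. Then replace each of these by two parallel edges, and declare the face between the two a ring. This gives a fractional routing in a ring network, with the same $x$. A routing of congestion $C$ in it gives a routing that uses each original edge $e$ at most $Cc_e$ times. Apply Theorem~\ref{thm:ring}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Subdivide every edge, and move each end of each demand to a new pendant vertex attached to it. Replace each original vertex $v$ by a cycle through its new neighbours, in their cyclic order around $v$. Declare the face that contained $v$ a ring. This is a ring network. A path of the original graph between the ends of a demand gives a path that uses only the rings of its vertices. Conversely, the sequence of rings used by a path between the new ends gives a walk between the original ends. Apply Theorem~\ref{thm:ring}.
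\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marg}]
Consider the sets of demands that can be routed with the congestion given by the theorems, which does not depend on $w$. The convex hull of their incidence vectors is down-closed in the nonnegative orthant. If it did not contain $(1-\eps)x$, some $w\ge0$ would satisfy $w(K)<(1-\eps)\,w\cdot x$ for all such sets $K$. This contradicts Theorem~\ref{thm:edge} or~\ref{thm:vertex}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ufp}]
We group the demands by size, as in~\cite{KS,CMS}. Scale so that $d_i\le1\le c_e$ for all $i$ and $e$. For $j\ge0$, class $j$ consists of the demands with $2^{-j-1}<d_i\le2^{-j}$. Let $F_j(e)$ be the sum of $f^i_P$ over the demands $i$ of class $j$ and the paths $P\ni e$. Then $\sum_j2^{-j}F_j(e)\le2c_e$.

Apply Theorem~\ref{thm:edge} to each class, with capacities $\lceil F_j(e)\rceil$, after deleting the edges of capacity zero. If $C$ is its congestion bound, the total size routed through $e$ is at most
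\[
C\sum_j2^{-j}\bigl(F_j(e)+1\bigr)\le C(2c_e+2)\le4Cc_e. \qedhere
\]
\end{proof}

\subsection{Polynomial-Time Algorithm}\label{sec:alg}

A fractional routing can be decomposed into polynomially many paths, from which we sample. No rule applies at a scale $r\ge k$, and $\rho(v)\le2k$ for every node. So Sections~\ref{sec:sample} and~\ref{sec:route} use only scales of size $O(k)$, and there are polynomially many clusters and test cuts. Rules~1, 2 and~4 can then be checked directly.

Rule~3 involves families of size $4^q$. The algorithm checks it only for $q\le q_0=\lceil\log_2k\rceil+1$, which takes polynomial time. Condition on any one demand being sampled. By~\eqref{eq:tail}, the probability that some set $Z'$ omitted in this way has load above its threshold is at most
\[
2Nk\sum_{q>q_0}q\,4^q2^{-\theta q}=O(2^{-\theta}).
\]
Outside this event, the algorithm selects exactly the set $K$.

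Each local routing of Lemma~\ref{lem:local} takes one maximum flow computation. If one of these flows does not exist, the algorithm returns the empty routing. This can happen only in the event above, so it lowers the expected weight by $O(2^{-\theta})\,w\cdot x$. Rule~3 was used only to show that these flows exist. So whenever they do, the proof of Lemma~\ref{lem:merge} applies to the selected set, and the congestion is $O(\theta)$. The labellings are computed from~\eqref{eq:step}, and the paths are extracted as in Lemma~\ref{lem:shift}(b).

\section{Discussion}\label{sec:conclusion}

We have shown that constant congestion suffices to keep almost all the weight of a fractional routing in a planar graph. Our theorems do not route \emph{all} the demands of a feasible instance with constant congestion. That would follow from a bound independent of $\eps$, by taking unit weights and $\eps<1/k$.

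This question is close to the conjecture of Chekuri, Shepherd and Weibel~\cite{CSW} that planar graphs have a constant integer flow-cut gap. A recent preprint~\cite{OpenAI} shows that planar metrics embed into $L_1$ with constant distortion. By~\cite{LLR}, the cut condition then gives a fractional routing of all demands with constant congestion. Combined with Corollary~\ref{cor:marg}, this yields a weak form of the conjecture: under the cut condition, there is a random integral routing of congestion $O(\log(1/\eps))$ that contains each demand with probability at least $1-\eps$. Nothing else in this paper depends on~\cite{OpenAI}.

Our proof does not cover non-uniform vertex capacities, and it relies on planar duality throughout. It also gives a large constant, mostly because each of the $3N$ merging steps may double the congestion. We expect that this constant can be brought down to the best possible value, at the price of a constant fraction of the weight.

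\begin{conjecture}
There is a constant $\gamma>0$ such that, for every fractional routing in an edge-capacitated planar graph and all weights, some routing of congestion $2$ has weight at least $\gamma\,w\cdot x$.
\end{conjecture}

\end{document}
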